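\documentclass[10pt]{amsart}

\usepackage{amsthm, amsmath, amssymb, mathtools, mathrsfs}
\usepackage[allcolors=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\sM}{\mathscr M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\UC}{UC}

\title{Exact discrete quantum groups are amenable at infinity}
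\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L67 (Primary), 46L55, 18M20 (Secondary).}
\keywords{Discrete quantum groups, exactness, amenable actions, property A, nuclearity}

\begin{document}

\begin{abstract}
We prove that the reduced $C^*$-algebra of a discrete quantum group is exact if and only if the quantum group acts amenably, in the sense of Vaes and Vergnioux, on a unital $C^*$-algebra. No unimodularity is assumed. Exactness is also equivalent to nuclearity of a uniform Roe algebra, to amenability of the action on the Furstenberg--Hamana boundary of the Drinfeld double, and to a version of Yu's property A for the representation category. As an application, every compact quantum group with commutative fusion rules has an exact reduced $C^*$-algebra.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Exactness entered the theory of $C^*$-algebras as a condition on tensor products, but for discrete groups it turned out to be a dynamical and geometric property. The reduced $C^*$-algebra of a discrete group is exact if and only if the group acts amenably on a compact space. This is also equivalent to Yu's property A \cite{Yu} and to nuclearity of the uniform Roe algebra \cite{HR,GK,Oza,AD02}. Kalantar and Kennedy showed that the compact space can always be taken to be the Furstenberg boundary \cite{KK}.

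For discrete quantum groups, one direction is due to Vaes and Vergnioux \cite{VV}. They defined amenable actions on unital $C^*$-algebras, showed that such an action on a nuclear $C^*$-algebra forces exactness, and constructed one for the free orthogonal quantum groups. The free unitary quantum groups were treated in \cite{VVV}. Later work introduced amenable actions on von Neumann algebras \cite{Moa,DCDR}, quantum Furstenberg boundaries \cite{KKSV,HHN}, and approximation properties for actions of tensor categories \cite{QAP}. The converse direction, that is, the quantum version of Ozawa's theorem \cite{Oza}, has to our knowledge remained open, even in the unimodular case.

The classical proof meets three obstacles. It averages against the canonical trace, whereas the Haar state need not be tracial (see \cite{Cra} for the role of this averaging). It produces functions on the group, whereas the definition in \cite{VV} asks for vectors that commute exactly with a noncommutative algebra. Finally, it uses that $\ell^\infty(\Gamma)$ is nuclear, which fails for most discrete quantum groups $\Gamma$.

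In this paper we prove the converse for all discrete quantum groups. We work with
\begin{enumerate}
\item a version of \emph{property A} for the representation category of the compact dual (see Definition \ref{defn:A}),
\item the algebra $\UC(\Gamma)\subseteq\ell^\infty(\Gamma)$ of elements on which the adjoint action of the compact dual is continuous, and the \emph{uniform Roe algebra} $\UC(\Gamma)\rtimes_r\Gamma$ (see Definition \ref{defn:UC}).
\end{enumerate}
For a discrete group, these are the usual notions.

\begin{thmintro}[Theorem \ref{thm:main}]\label{thmA}
Let $G$ be a compact quantum group with discrete dual $\Gamma$. The following are equivalent:
\begin{enumerate}
\item $C_r(G)$ is exact.
\item $\Rep G$ has property A.
\item $\UC(\Gamma)$ is nuclear and the action of $\Gamma$ on it is amenable.
\item $\Gamma$ acts amenably on some unital $C^*$-algebra.
\item $\UC(\Gamma)\rtimes_r\Gamma$ is nuclear.
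\end{enumerate}
If $C_r(G)$ is separable, the algebra in \textup{(4)} can be chosen separable and nuclear.
\end{thmintro}

In particular, we recover the invariance of exactness under monoidal equivalence from \cite{VV}. We also extend the theorem of Kalantar and Kennedy:

\begin{thmintro}[Theorem \ref{thm:boundary}]\label{thmB}
Let $B$ be the Furstenberg--Hamana boundary of the Drinfeld double of $G$, as constructed in \cite{HHN}. Then $C_r(G)$ is exact if and only if the action of $\Gamma$ on $B$ is amenable, if and only if $B\rtimes_r\Gamma$ is nuclear.
\end{thmintro}

Property A can sometimes be verified or ruled out from the fusion rules and quantum dimensions alone:

\begin{thmintro}[Theorems \ref{thm:fusion} and \ref{thm:Yu}]\label{thmC}
If the fusion algebra of $G$ is weakly amenable, for example if it is commutative, then $C_r(G)$ is exact. If $C_r(G)$ is exact, then the coarse space of irreducible representations of $G$ has Yu's property A.
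\end{thmintro}

The commutative case is a counterpart of Monod's theorem that Gelfand pairs have cocompact amenable subgroups \cite{Mon}, although our proof is different.

Our strategy has a parallel in Kranz's work on amenable groupoid actions \cite{Kra}, which builds on \cite{AD87}. There, a completely positive map coming from an approximation property of the crossed product is restricted to the center of the coefficient algebra, where square roots give almost invariant central vectors. Conversely, such vectors survive maximal tensor products and therefore give nuclearity. In our setting the center of $\ell^\infty(\Gamma)$ is not invariant under translation, so we restrict to algebras of intertwiners instead. On these algebras the quantum trace is a trace, whether or not the Haar state is. We can therefore take square roots, and the resulting vectors are exactly central because they are intertwiners. To compare them we use the regular half-braiding of \cite{NY16}.

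The following questions are not settled here.
\begin{enumerate}
\item Does an exact discrete quantum group act amenably on its Furstenberg boundary in the sense of \cite{KKSV}? Our proof of Theorem \ref{thmB} uses equivariance for $G$ as well as for $\Gamma$.
\item Does nuclearity of $B\rtimes_r\Gamma$ imply a form of amenability of the action for general $B$? For $B=\C$ this is the well-known question whether nuclearity of $C_r(G)$ implies coamenability.
\item Is exactness determined by the fusion rules and the quantum dimensions?
\end{enumerate}

\section{Preliminaries}

\subsection{Notation and exactness}
We write $\odot$ for algebraic and $\otimes$ for minimal tensor products, and abbreviate ``unital completely positive'' to ucp. If $H$ is a Hilbert space and $B$ a unital $C^*$-algebra, we regard $\xi\in H\odot B$ as an operator from $B$ to the Hilbert module $H\otimes B$. Thus $\xi^*\xi\in B$ is the inner product. We use exactness in the following standard form, as in \cite{Oza}.

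\begin{lem}\label{lem:exact}
Let $A\subseteq\cL(H)$ be a unital exact $C^*$-subalgebra and let $(p_i)$ be an increasing net of finite rank projections converging strongly to $1$. Let $u\in M_n(A)$ be unitary and $\varepsilon>0$. Then there are an index $i$, a Hilbert space $K$ and an isometry $\cV\colon H\to p_iH\otimes K$ with
\[\|(u\otimes 1_K)(1_n\otimes\cV)-(1_n\otimes\cV)u\|\leq\varepsilon.\]
\end{lem}
\begin{proof}
The inclusion $A\subseteq\cL(H)$ is nuclear \cite[Thm.~3.9.1]{BO}. So there are ucp maps $\phi\colon A\to M_k$ and $\psi\colon M_k\to\cL(H)$ such that $\psi\phi$ is as close to the identity as we like on the entries of $u$. By Arveson's theorem and \cite[Cor.~1.6.3]{BO}, we may assume that $\phi$ is a normal ucp map on $\cL(H)$. Choose states $\omega_i$ on $\cL(p_iH)$. The maps $\phi_i(y)\coloneqq\phi(y)+\omega_i(y)\phi(1-p_i)$ are ucp on $\cL(p_iH)$, and $\phi_i(p_iap_i)\to\phi(a)$ for $a\in A$. Write $\psi\phi_i=\cV^*(\,\cdot\otimes1_K)\cV$ by Stinespring's theorem. For suitable choices, $(1_n\otimes \cV)^*(u\otimes1_K)(1_n\otimes\cV)$ is within $\varepsilon^2/2$ of $u$. Expanding the square of the norm in the statement finishes the proof.
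\end{proof}

\subsection{Representations and traces}
We follow the conventions of \cite[Ch.~1 and 2]{NT}. Throughout, $G$ is a compact quantum group with Hopf $*$-algebra $\cO(G)$, Haar state $h$ and discrete dual $\Gamma$. We write $L^2$ for the GNS space of $h$ and $\Omega$ for its cyclic vector. The state $h$ is faithful on the closure $C_r(G)$ of $\cO(G)$ in $\cL(L^2)$.

The letters $U,V,W$ denote finite-dimensional unitary representations, given by unitaries $u^U\in\cL(H_U)\otimes\cO(G)$, with $u^{U\otimes V}=u^U_{13}u^V_{23}$. We write $\Mor(U,V)$ and $\End(U)$ for spaces of intertwiners. We fix a set $I$ of representatives of the irreducible representations, containing the trivial representation $\one$, and denote its elements by $\alpha,\beta,\gamma,x$. We put $N_{UV}^\gamma\coloneqq\dim\Mor(\gamma,U\otimes V)$. A \emph{decomposition} of $W$ is a finite family of isometries $v\in\Mor(\gamma_v,W)$ with $\gamma_v\in I$ and $\sum_vvv^*=1$.

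Let $\rho_U\in\cL(H_U)$ be the Woronowicz operator. It is positive, invertible and natural in $U$, and $\rho_{U\otimes V}=\rho_U\otimes\rho_V$. The quantum dimension is $d(U)\coloneqq\tr(\rho_U)=\tr(\rho_U^{-1})$, where $\tr$ is the ordinary trace. The vectors
\[R_U\coloneqq\sum_i\bar e_i\otimes\rho_U^{-1/2}e_i\in\Mor(\one,\bar U\otimes U),\qquad \bar R_U\coloneqq\sum_i\rho_U^{1/2}e_i\otimes\bar e_i\in\Mor(\one,U\otimes\bar U)\]
satisfy the conjugate equations $(\bar R_U^*\otimes1)(1\otimes R_U)=1$ and $(R_U^*\otimes1)(1\otimes\bar R_U)=1$.

For $y\in\End(W)$ put $\Tr(y)\coloneqq\tr(\rho_W^{-1}y)=\tr(\rho_Wy)$. This is a faithful \emph{trace} on $\End(W)$. We also use the state
\[\varphi_U\coloneqq d(U)^{-1}\tr(\rho_U^{-1}\,\cdot\,)\]
on all of $\cL(H_U)$, which satisfies $\varphi_{U\otimes V}=\varphi_U\otimes\varphi_V$. The partial traces
\begin{align*}
y&\mapsto(R_U^*\otimes1)(1\otimes y)(R_U\otimes1)=d(U)(\varphi_U\otimes\id)(y),\\
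y&\mapsto(1\otimes\bar R_V^*)(y\otimes1)(1\otimes\bar R_V)
\end{align*}
map $\End(U\otimes V)$ to $\End(V)$ and to $\End(U)$ respectively, and both preserve $\Tr$.

If $\gamma\subseteq U\otimes\alpha$, then $\alpha\subseteq\bar U\otimes\gamma$ and hence $d(\gamma)\geq d(\alpha)/d(U)$. It follows that $U\otimes\alpha$ has at most $d(U)^2$ irreducible summands, and that
\begin{equation}\label{eq:normtrace}
\|y\|\leq\frac{d(U)}{d(\alpha)}\Tr(y)\qquad\text{for all positive }y\in\End(U\otimes\alpha).
\end{equation}
Frobenius reciprocity is the linear bijection $\Mor(x,W\otimes\beta)\to\Mor(\bar\beta,\bar x\otimes W)$ given by
\[v^\vee\coloneqq(1_{\bar x}\otimes1_W\otimes\bar R_\beta^*)(1_{\bar x}\otimes v\otimes1_{\bar\beta})(R_x\otimes1_{\bar\beta}).\]
It preserves the inner products defined by $\Tr$. Identifying endomorphisms of irreducible representations with scalars, we thus have
\begin{equation}\label{eq:frob}
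w^{\vee*}v^\vee=\frac{d(x)}{d(\beta)}\,w^*v,\qquad v,w\in\Mor(x,W\otimes\beta).
\end{equation}

\subsection{The regular representation}
Choose orthonormal bases $(e_i)$ of the spaces $H_x$ consisting of eigenvectors of $\rho_x$. By the orthogonality relations we may identify
\[L^2=\bigoplus_{x\in I}H_x\otimes\bar H_x,\qquad u^x_{ij}\Omega=d(x)^{-1/2}\,e_j\otimes\overline{\rho_x^{-1/2}e_i}.\]
For $S\subseteq I$ let $L^2_S$ be the sum of the terms with $x\in S$. We use two representations of $G$ on $L^2$. The \emph{regular representation} $L$ acts by $x$ on $H_x$ and trivially on $\bar H_x$. The \emph{adjoint representation} is $Z\coloneqq\bigoplus_xx\otimes\bar x$.

Let $X^U$ be the unitary $u^U$ acting on $H_U\otimes L^2$, and let $c_U\colon H_U\otimes L^2\to L^2\otimes H_U$ be $X^U$ followed by the flip. These unitaries are natural in $U$ and satisfy
\begin{equation}\label{eq:braid}
c_{U\otimes V}=(c_U\otimes1_V)(1_U\otimes c_V).
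\end{equation}
The next lemma identifies $c$ with the regular half-braiding of \cite{NY16}.

\begin{lem}\label{lem:c}
For $v\in\Mor(x,U\otimes\beta)$ we have
\begin{equation}\label{eq:c}
c_U(v\otimes1_{\bar\beta})=\left(\frac{d(\beta)}{d(x)}\right)^{1/2}1_x\otimes v^\vee
\end{equation}
as maps $H_x\otimes\bar H_\beta\to H_x\otimes\bar H_x\otimes H_U$. Consequently:
\begin{enumerate}
\item $c_U$ intertwines $U\otimes Z$ with $Z\otimes U$.\label{item:cZ}
\item $X^U$ intertwines $U\otimes L$ with the multiple of $L$ on $H_U\otimes L^2$. In particular, it maps the sum of the isotypic components of $U\otimes L$ of types in $S$ onto $H_U\otimes L^2_S$.\label{item:cL}
\end{enumerate}
\end{lem}
\begin{proof}
Put $J_W\coloneqq c_W(\,\cdot\otimes\Omega)$. Our description of $L^2$ says that $J_x=d(x)^{-1/2}1_x\otimes R_x$. By \eqref{eq:braid} and naturality,
\[(c_U\otimes1_\beta)(1_U\otimes J_\beta)v=J_{U\otimes\beta}v=(1\otimes v)J_x.\]
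Tensor this identity on the right with $1_{\bar\beta}$ and apply $\bar R_\beta^*$ to the last two legs. By the conjugate equations the left side becomes $d(\beta)^{-1/2}c_U(v\otimes1_{\bar\beta})$. The right side becomes $d(x)^{-1/2}1_x\otimes v^\vee$. This proves \eqref{eq:c}. Both consequences follow because the ranges of the maps $v\otimes1_{\bar\beta}$ span a dense subspace of $H_U\otimes L^2$.
\end{proof}

\subsection{Actions and crossed products}
An \emph{action} of $\Gamma$ on a unital $C^*$-algebra $B$ is a family of unital $*$-homomorphisms $\sigma_U\colon B\to\cL(H_U)\otimes B$, natural in $U$, with $\sigma_\one=\id$ and $\sigma_{U\otimes V}=(\id\otimes\sigma_V)\sigma_U$. We extend $\sigma$ to infinite direct sums of representations.

The \emph{full crossed product} $B\rtimes\Gamma$ is the universal unital $C^*$-algebra generated by $B$ and $\cO(G)$ subject to
\[(1\otimes b)u^U=u^U\sigma_U(b),\qquad b\in B.\]
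The span of $\cO(G)B$ is dense in it. By Lemma \ref{lem:c}\eqref{item:cL}, it acts on $L^2\otimes B$ by $a\mapsto a\otimes1$ for $a\in\cO(G)$ and $b\mapsto\sigma_L(b)$ for $b\in B$. The image is the \emph{reduced crossed product} $B\rtimes_r\Gamma$, which contains $C_r(G)$. The dual action is the $*$-homomorphism
\[\delta\colon B\rtimes\Gamma\to C_r(G)\otimes(B\rtimes\Gamma),\qquad\delta(ab)=\Delta(a)(1\otimes b).\]
The map $(h\otimes\id)\delta$ sends $ab$ to $h(a)b$. It agrees with compression by $\Omega\otimes1$, so it factors through $B\rtimes_r\Gamma$.

Every element $b$ of $\ell^\infty(\Gamma)=\prod_{\alpha\in I}\cL(H_\alpha)$ extends by naturality to operators $b_W\coloneqq\sum_vvb_{\gamma_v}v^*$ on all representations. The \emph{translation action} on $\ell^\infty(\Gamma)$ is given by $\sigma_U(b)_\alpha\coloneqq b_{U\otimes\alpha}$.

\begin{defn}[cp.~\cite{NY14}]\label{defn:UC}
Let $\sM(V,W)\subseteq\cL(H_V,H_W)\otimes\ell^\infty(\Gamma)$ be the space of bounded families $(T_\alpha)_{\alpha\in I}$ with $T_\alpha\in\Mor(V\otimes\alpha,W\otimes\alpha)$. We denote by $\UC(\Gamma)\subseteq\ell^\infty(\Gamma)$ the closed linear span of the matrix entries of all these families.
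\end{defn}

Since $(1_{\bar V}\otimes T)(R_V\otimes1)\in\sM(\one,\bar V\otimes W)$ for $T\in\sM(V,W)$, it is enough to use $V=\one$.

\begin{lem}\label{lem:UC}
The space $\UC(\Gamma)$ is a translation invariant unital $C^*$-algebra. The formula $\kappa(b)_\alpha\coloneqq c_\alpha(b_\alpha\otimes1)c_\alpha^*$ defines a unital $*$-homomorphism
\[\kappa\colon\UC(\Gamma)\to C_r(G)\otimes\UC(\Gamma),\]
and $(h\otimes\id)\kappa$ takes values in the center $\ell^\infty(I)$. An element $T\in\cL(H_V,H_W)\otimes\UC(\Gamma)$ belongs to $\sM(V,W)$ if and only if
\begin{equation}\label{eq:kappa}
(\id\otimes\kappa)(T)=(u^W)^*_{12}T_{13}u^V_{12}.
\end{equation}
\end{lem}
\begin{proof}
We have $\sM(V,W)^*=\sM(W,V)$ and $(\id\otimes\sigma_U)(\sM(V,W))\subseteq\sM(V\otimes U,W\otimes U)$. If $T\in\sM(\one,W)$ and $T'\in\sM(\one,W')$, then the products of their entries are entries of $(1_{W'}\otimes T)T'\in\sM(\one,W'\otimes W)$. This proves the first statement. The $\alpha$-component of \eqref{eq:kappa} is a rearrangement of the condition that $T_\alpha$ is an intertwiner. It shows in particular that $\kappa$ has the stated range. For $V=\one$, applying $h$ to \eqref{eq:kappa} projects $T$ onto the invariant vectors of $W$. The entries of the result lie in $\prod_\alpha\End(\alpha)=\ell^\infty(I)$.
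\end{proof}

\section{Property A for representation categories}

For a representation $W$ we consider the von Neumann algebra
\[\cN_W\coloneqq\prod_{\beta\in I}\End(W\otimes\beta).\]
An element $z\in\cN_W$ extends by naturality to an intertwiner $z_M$ of $W\otimes M$ for every representation $M$, including $M=L$. For finite $S\subseteq I$, let $P_S\in\cN_W$ be the central projection onto the isotypic components of types in $S$. By Frobenius reciprocity, $P_S\cN_W$ is finite-dimensional. The left partial trace gives a ucp map $\varphi_U\otimes\id\colon\cN_{U\otimes W}\to\cN_W$.

An \emph{$S$-family} is a family $\theta=(\theta_\alpha)_{\alpha\in I}$ of states $\theta_\alpha$ on $\cN_\alpha$ with $\theta_\alpha(P_S)=1$. We extend it to all representations by
\begin{equation}\label{eq:extend}
\theta_W(z)\coloneqq\sum_v\frac{d(\gamma_v)}{d(W)}\,\theta_{\gamma_v}(v^*zv),\qquad z\in\cN_W.
\end{equation}
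Here $v$ runs through a decomposition of $W$ and acts on the first leg. The result does not depend on the decomposition. The \emph{defect} of $\theta$ is
\[D_U(\alpha)\coloneqq\|\theta_{U\otimes\alpha}-\theta_\alpha\circ(\varphi_U\otimes\id)\|.\]

\begin{defn}\label{defn:A}
The category $\Rep G$ has \emph{property A} if for every $U$ and every $\varepsilon>0$ there are a finite set $S\subseteq I$ and an $S$-family with $D_U(\alpha)\leq\varepsilon$ for all $\alpha\in I$.
\end{defn}

\begin{rem}\label{rem:sub}
\begin{enumerate}
\item Suppose that $\Gamma$ is a discrete group. Then $\theta_g$ is a probability measure on $g^{-1}S$ and $D_s(g)=\|\theta_{sg}-\theta_g\|_1$, so we recover Yu's property A.
\item If $U'\subseteq U$, then restricting to a corner gives $d(U')D_{U'}\leq d(U)D_U$. So it suffices to consider self-conjugate $U$.
\end{enumerate}
\end{rem}

\begin{thm}\label{thm:exactA}
If $C_r(G)$ is exact, then $\Rep G$ has property A.
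\end{thm}
\begin{proof}
Fix $U$ and $\varepsilon>0$. Apply Lemma \ref{lem:exact} to $X^U$ and the projections onto the spaces $L^2_S$. We obtain a finite set $S$ and an isometry $\cV\colon L^2\to L^2_S\otimes K$ with
\[\|(X^U\otimes1_K)^*(1_U\otimes\cV)X^U-1_U\otimes\cV\|\leq\varepsilon.\]
For every $W$ define an isometry
\[Y_W\colon H_W\to H_W\otimes L^2\otimes K,\qquad Y_W\coloneqq(X^W\otimes1_K)^*(1_W\otimes\cV)X^W(\,\cdot\otimes\Omega).\]
These isometries are natural in $W$, although they need not be intertwiners. Since $X^{U\otimes\alpha}=X^U_{13}X^\alpha_{23}$, we have
\begin{equation}\label{eq:Y}
\|Y_{U\otimes\alpha}-1_U\otimes Y_\alpha\|\leq\varepsilon,\qquad\alpha\in I.
\end{equation}
Define a state on $\cN_W$ by
\[\theta_W(z)\coloneqq\varphi_W\big(Y_W^*(z_L\otimes1_K)Y_W\big).\]
By naturality of $Y_W$ and $\rho_W$, these states satisfy \eqref{eq:extend}. By Lemma \ref{lem:c}\eqref{item:cL}, the projection $(P_S)_L\otimes1_K$ fixes the range of $Y_\alpha$. Hence $\theta$ is an $S$-family. For $z\in\cN_{U\otimes\alpha}$, the identity $\varphi_{U\otimes\alpha}=\varphi_U\otimes\varphi_\alpha$ gives
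\[\theta_\alpha\big((\varphi_U\otimes\id)(z)\big)=\varphi_{U\otimes\alpha}\big((1_U\otimes Y_\alpha)^*(z_L\otimes1_K)(1_U\otimes Y_\alpha)\big).\]
Now \eqref{eq:Y} implies $D_U(\alpha)\leq2\varepsilon$.
\end{proof}

We next pass from states to intertwiners. For a finitely supported $y\in\cN_W$ we write $\Tr(y)\coloneqq\sum_\beta\Tr(y_\beta)$, $\|y\|_2^2\coloneqq\Tr(y^*y)$ and
\[\eta(y)\coloneqq\sum_\beta(y_\beta\otimes1_{\bar\beta})(1_W\otimes\bar R_\beta)\in\Mor(W,W\otimes Z).\]
Then $\eta(y)^*\eta(y)$ is the sum of the right partial traces of the $y_\beta^*y_\beta$, so
\begin{equation}\label{eq:eta}
\Tr(\eta(y)^*\eta(y))=\|y\|_2^2.
\end{equation}

The $S$-families $\theta$ correspond bijectively to families of positive elements $t_\alpha\in P_S\cN_\alpha$ with $\|t_\alpha\|_2^2=d(\alpha)$, through $\theta_\alpha=d(\alpha)^{-1}\Tr(t_\alpha^2\,\cdot\,)$. We call $t$ the \emph{square root} of $\theta$, and put
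\[t_W\coloneqq\sum_vvt_{\gamma_v}v^*,\qquad\eta_W\coloneqq\eta(t_W),\qquad Q_U(\alpha)\coloneqq\frac{\|t_{U\otimes\alpha}-1_U\otimes t_\alpha\|_2^2}{d(U)d(\alpha)}.\]

\begin{lem}\label{lem:root}
Let $\theta$ be an $S$-family with square root $t$.
\begin{enumerate}
\item We have $Q_U(\alpha)\leq D_U(\alpha)\leq2Q_U(\alpha)^{1/2}$.\label{item:PS}
\item The maps $\eta_W\in\Mor(W,W\otimes Z)$ are isometries and natural in $W$, and
\[\|\eta_{U\otimes\alpha}-1_U\otimes\eta_\alpha\|^2\leq d(U)^2D_U(\alpha).\]\label{item:inv}
\item The range of $c_\alpha\eta_\alpha$ is contained in $L^2_S\otimes H_\alpha$.\label{item:supp}
\end{enumerate}
\end{lem}
\begin{proof}
With respect to $\Tr/(d(U)d(\alpha))$, the states $\theta_{U\otimes\alpha}$ and $\theta_\alpha\circ(\varphi_U\otimes\id)$ have densities $t_{U\otimes\alpha}^2$ and $1_U\otimes t_\alpha^2$. Hence
\begin{equation}\label{eq:D}
D_U(\alpha)=\frac{\Tr|t_{U\otimes\alpha}^2-1_U\otimes t_\alpha^2|}{d(U)d(\alpha)}.
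\end{equation}
For positive elements $t,t'$ of a finite-dimensional $C^*$-algebra with a trace, the Powers--St\o rmer inequality \cite[Prop.~6.2.4]{BO} says that
\[\|t-t'\|_2^2\leq\Tr|t^2-t'^2|\leq\|t-t'\|_2\,\|t+t'\|_2.\]
This gives \eqref{item:PS}.

The operator $\eta_\alpha^*\eta_\alpha$ is a scalar, and it has trace $d(\alpha)$ by \eqref{eq:eta}. So $\eta_\alpha$ is an isometry. Naturality follows from that of $t_W$. The difference in \eqref{item:inv} equals $\eta(t_{U\otimes\alpha}-1_U\otimes t_\alpha)$. By \eqref{eq:normtrace} and \eqref{eq:eta}, its squared norm is at most $d(U)^2Q_U(\alpha)$. This proves \eqref{item:inv}.

Finally, $P_St_\alpha=t_\alpha$ implies $(P_S)_L\eta_\alpha=\eta_\alpha$. So \eqref{item:supp} follows from Lemma \ref{lem:c}\eqref{item:cL}.
\end{proof}

\section{Amenable actions}

\subsection{Amenability and crossed products}

\begin{defn}[{\cite[Def.~4.1]{VV}}]\label{defn:amenable}
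An action $\sigma$ of $\Gamma$ on a unital $C^*$-algebra $B$ is \emph{amenable} if for every $U$ and every $\varepsilon>0$ there are a finite set $S\subseteq I$ and $\xi\in L^2_S\odot B$ such that
\begin{enumerate}
\item $\xi^*\xi=1$,
\item $\sigma_Z(b)\xi=\xi b$ for all $b\in B$,\label{item:central}
\item $\|(c_U\otimes1)(1_U\otimes\xi)-(\id\otimes\sigma_U)(\xi)\|\leq\varepsilon$ in $\cL(H_U,L^2\otimes H_U)\otimes B$.\label{item:almost}
\end{enumerate}
\end{defn}

We have translated the definition into our conventions. In \cite{VV}, the vectors lie in the Hilbert module $L^2\otimes B$ and $\xi^*\xi$ only tends to $1$. This makes no difference, since one can truncate $\xi$ and then normalize by the central element $\xi^*\xi$. For a discrete group, condition \eqref{item:central} says that $\xi$ takes values in the center of $B$. Condition \eqref{item:almost} passes to subrepresentations and direct sums. Thus an amenable action has a net $(\xi_i)$ for which the norm in \eqref{item:almost} tends to zero for every $U$.

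The next theorem is essentially \cite[Prop.~4.4]{VV}. We prove it because we need the argument a second time.

\begin{thm}\label{thm:VV}
Suppose that $\Gamma$ acts amenably on a unital $C^*$-algebra $B$. Then $B\rtimes\Gamma=B\rtimes_r\Gamma$, and $C_r(G)$ is exact. If $B$ is nuclear, then so is $B\rtimes_r\Gamma$.
\end{thm}

The proof rests on the following lemma, which combines a tensor product argument like that of \cite{Kra} with the use of faithful expectations in \cite{DLRZ}.

\begin{lem}\label{lem:nuclear}
Let $A$ be a unital $C^*$-algebra and $\delta\colon A\to C_r(G)\otimes A$ a unital $*$-homomorphism. Suppose that $E\coloneqq(h\otimes\id)\delta$ takes values in a unital $C^*$-subalgebra $A_0$. Suppose also that there is a net $\zeta_i\in L^2\odot A$ with $\zeta_i^*\zeta_i=1$ and
\begin{equation}\label{eq:zeta}
\|\delta(a)\zeta_i-\zeta_ia\|\to0
\end{equation}
for all $a$ in a set that generates a dense subalgebra of $A$. Then $\zeta_i^*\delta(a)\zeta_i\to a$ for all $a\in A$, and $E$ is faithful. If $A_0$ is nuclear, then so is $A$.
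\end{lem}
\begin{proof}
The elements satisfying \eqref{eq:zeta} form a closed subalgebra, which proves the first statement. Let $C$ be a unital $C^*$-algebra. By the universal property, $\delta$ induces a $*$-homomorphism
\[\delta_C\colon A\otimes_{\max}C\to C_r(G)\otimes(A\otimes_{\max}C).\]
We have $\zeta_i^*\delta_C(z)\zeta_i\to z$ for elementary tensors $z$, hence for all $z$. So $\delta_C$ is injective. Since $h$ is faithful, the positive map $E_C\coloneqq(h\otimes\id)\delta_C$ is faithful. For $C=\C$, this shows that $E$ is faithful.

If $A_0$ is nuclear, then $E_C$ equals the composition
\[A\otimes_{\max}C\to A\otimes C\xrightarrow{E\otimes\id}A_0\otimes C=A_0\otimes_{\max}C\to A\otimes_{\max}C,\]
as one sees on elementary tensors. Since $E_C$ is faithful, the first arrow is injective. Thus $A$ is nuclear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:VV}]
Let $\xi$ be as in Definition \ref{defn:amenable} and put $\zeta\coloneqq u^Z\xi\in L^2_S\odot(B\rtimes\Gamma)$. Then $\zeta^*\zeta=1$, and for $b\in B$ we have
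\[\delta(b)\zeta=(1\otimes b)u^Z\xi=u^Z\sigma_Z(b)\xi=\zeta b.\]
We also have $(\id\otimes\delta)(u^U)(1_U\otimes\zeta)=X^U_{12}u^{U\otimes Z}(1_U\otimes\xi)$. After flipping the first two legs and using Lemma \ref{lem:c}\eqref{item:cZ}, this becomes
\[(c_U\otimes1)u^{U\otimes Z}(1_U\otimes\xi)=u^{Z\otimes U}(c_U\otimes1)(1_U\otimes\xi).\]
The right side is within $\varepsilon$ of
\[u^Z_{13}u^U_{23}(\id\otimes\sigma_U)(\xi)=u^Z_{13}\xi_{13}u^U_{23}=\zeta_{13}u^U_{23}.\]
So we obtain a net satisfying \eqref{eq:zeta} on $B\cup\cO(G)$. By Lemma \ref{lem:nuclear}, the map $(h\otimes\id)\delta$ is faithful on $B\rtimes\Gamma$. It factors through $B\rtimes_r\Gamma$, so the two crossed products agree. The lemma also gives the statement about nuclearity.

It remains to prove exactness. For $a\in C_r(G)$ we have $\delta(a)=u^L(a\otimes1)(u^L)^*$, and $u^L$ commutes with the projection onto $L^2_S$. Hence $a\mapsto\zeta^*\delta(a)\zeta$ factors through the matrix algebra $\cL(L^2_S)$ by ucp maps. These maps converge to the inclusion $C_r(G)\subseteq B\rtimes_r\Gamma$, which is therefore nuclear. Thus $C_r(G)$ is exact.
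\end{proof}

\subsection{Amenability at infinity}

\begin{thm}\label{thm:main}
The following are equivalent:
\begin{enumerate}
\item $C_r(G)$ is exact.\label{m1}
\item $\Rep G$ has property A.\label{m2}
\item $\UC(\Gamma)$ is nuclear and the translation action on it is amenable.\label{m3}
\item $\Gamma$ acts amenably on some unital $C^*$-algebra.\label{m4}
\item $\UC(\Gamma)\rtimes_r\Gamma$ is nuclear.\label{m5}
\end{enumerate}
If $I$ is countable, the algebra in \eqref{m4} can be chosen separable and nuclear.
\end{thm}
\begin{proof}
The implication \eqref{m1} $\Rightarrow$ \eqref{m2} is Theorem \ref{thm:exactA}, and \eqref{m3} $\Rightarrow$ \eqref{m4} is trivial. Theorem \ref{thm:VV} gives \eqref{m4} $\Rightarrow$ \eqref{m1} and \eqref{m3} $\Rightarrow$ \eqref{m5}. Subalgebras of nuclear $C^*$-algebras are exact, so \eqref{m5} $\Rightarrow$ \eqref{m1}.

We prove \eqref{m2} $\Rightarrow$ \eqref{m3}. Fix $U$ and $\varepsilon>0$. By Lemma \ref{lem:root}, there is an $S$-family whose isometries satisfy $\|\eta_{U\otimes\alpha}-1_U\otimes\eta_\alpha\|\leq\varepsilon$ for all $\alpha$. Put
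\begin{equation}\label{eq:xi}
\xi_\alpha\coloneqq c_\alpha\eta_\alpha\colon H_\alpha\to L^2_S\otimes H_\alpha.
\end{equation}
By Lemma \ref{lem:c}\eqref{item:cZ}, this is an isometric intertwiner from $\alpha$ to $Z\otimes\alpha$. Hence $\xi\coloneqq(\xi_\alpha)_\alpha$ belongs to $L^2_S\odot\UC(\Gamma)$ and satisfies $\xi^*\xi=1$. For $b\in\UC(\Gamma)$ we have $b_{Z\otimes\alpha}\xi_\alpha=\xi_\alpha b_\alpha$, which is the centrality condition. By naturality and \eqref{eq:braid},
\[(\id\otimes\sigma_U)(\xi)_\alpha=c_{U\otimes\alpha}\eta_{U\otimes\alpha},\qquad(c_U\otimes1_\alpha)(1_U\otimes\xi_\alpha)=c_{U\otimes\alpha}(1_U\otimes\eta_\alpha).\]
These operators differ by at most $\varepsilon$, so the action is amenable.

The same vectors give nuclearity. Let $T\in\sM(\one,U)$, let $e\in H_U$ be a unit vector, and put $b\coloneqq(e^*\otimes1)T$. Naturality gives $(T_\alpha\otimes1)\eta_\alpha=\eta_{U\otimes\alpha}T_\alpha$, and therefore
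\begin{align*}
(\kappa(b)\xi-\xi b)_\alpha&=c_\alpha\big((b_\alpha\otimes1)\eta_\alpha-\eta_\alpha b_\alpha\big)\\
&=c_\alpha(e^*\otimes1\otimes1)(\eta_{U\otimes\alpha}-1_U\otimes\eta_\alpha)T_\alpha.
\end{align*}
Thus $\|\kappa(b)\xi-\xi b\|\leq\varepsilon\|T\|$. Letting $U$ grow and $\varepsilon$ shrink, we obtain a net satisfying \eqref{eq:zeta} for $\kappa$. By Lemma \ref{lem:UC}, we may apply Lemma \ref{lem:nuclear} with the commutative algebra $A_0=\ell^\infty(I)$. So $\UC(\Gamma)$ is nuclear.

If $I$ is countable, the net can be taken to be a sequence $(\xi_n)$. Consider the smallest unital $*$-algebra that contains the entries of all $\xi_n$ and is stable under taking entries of $\sigma_U(b)$ and slices of $\kappa(b)$. By \eqref{eq:kappa} it has countable dimension. Its closure $B$ is separable, and the $\xi_n$ show that the action on $B$ is amenable. Lemma \ref{lem:nuclear}, applied with $A_0=B\cap\ell^\infty(I)$, shows that $B$ is nuclear.
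\end{proof}

\subsection{Boundaries}
Call a ucp map $\Phi\colon\UC(\Gamma)\to\UC(\Gamma)$ \emph{equivariant} if it commutes with $\kappa$ and with all $\sigma_U$. Suppose that $\Phi$ is also idempotent. By \cite{CE}, its range is a $C^*$-algebra $B_\Phi$ for the product $(a,b)\mapsto\Phi(ab)$. Moreover, $\Phi$ restricts to a $*$-homomorphism onto $B_\Phi$ from the $C^*$-subalgebra $C_\Phi\subseteq\UC(\Gamma)$ generated by the range. The translation action restricts to both algebras, and this $*$-homomorphism intertwines the two actions.

The Furstenberg--Hamana boundary of the Drinfeld double is of the form $B_\Phi$ for a minimal equivariant idempotent $\Phi$ \cite{HHN}. For a discrete group it is the algebra of continuous functions on the Furstenberg boundary. Theorem \ref{thmB} is thus a special case of the following.

\begin{thm}\label{thm:boundary}
Let $\Phi$ be an equivariant ucp idempotent on $\UC(\Gamma)$. The following are equivalent:
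\begin{enumerate}
\item $C_r(G)$ is exact.
\item The action of $\Gamma$ on $B_\Phi$ is amenable.
\item $B_\Phi\rtimes_r\Gamma$ is nuclear.
\end{enumerate}
\end{thm}

Applying $\Phi$ to the vectors \eqref{eq:xi} may decrease their norm. We therefore apply it to the densities $t_\alpha^2$ and take square roots afterwards. This requires a description of the densities as matrices over $\UC(\Gamma)$. For a finitely supported $T\in\cN_W$, put
\[\chi(T)\coloneqq c_W\,\eta\big((d(\beta)^{-1/2}T_\beta)_\beta\big)\in\Mor(W,Z\otimes W).\]
By Frobenius reciprocity, there are unique elements $F_x(T)\in\End(\bar x\otimes W)$ with
\[\chi(T)=\sum_{x\in I}d(x)^{-1/2}(1_x\otimes F_x(T))(\bar R_x\otimes1_W).\]

\begin{lem}\label{lem:F}
We have $F_x(T)=F_x(P_{\{x\}}T)$, and $F_x$ is a $\Tr$-preserving linear order isomorphism from $P_{\{x\}}\cN_W$ onto $\End(\bar x\otimes W)$. For positive, finitely supported $t\in\cN_W$ we have
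\begin{equation}\label{eq:sqrt}
c_W\eta(t)=\sum_{x\in I}\big(1_x\otimes F_x(t^2)^{1/2}\big)(\bar R_x\otimes1_W).
\end{equation}
\end{lem}
\begin{proof}
Let $v,w\in\Mor(x,W\otimes\beta)$. The conjugate equations give
\[(w^*\otimes1_{\bar\beta})(1_W\otimes\bar R_\beta)=(1_x\otimes w^{\vee*})(\bar R_x\otimes1_W).\]
Together with \eqref{eq:c}, this yields
\begin{equation}\label{eq:rankone}
c_W\eta(vw^*)=\left(\frac{d(\beta)}{d(x)}\right)^{1/2}(1_x\otimes v^\vee w^{\vee*})(\bar R_x\otimes1_W).
\end{equation}
Hence $F_x(vw^*)=v^\vee w^{\vee*}$, and $F_{x'}(vw^*)=0$ for $x'\neq x$. By \eqref{eq:frob}, the restriction of $F_x$ to the block indexed by $\beta$ is $d(x)/d(\beta)$ times a $*$-isomorphism onto the $\bar\beta$-isotypic block of $\End(\bar x\otimes W)$, and it preserves $\Tr$. This proves the first statement.

For \eqref{eq:sqrt}, diagonalize $t=\sum_v\lambda_vvv^*$ with isometries $v$ whose ranges are mutually orthogonal. The ranges of the $v^\vee$ are then mutually orthogonal too, and $(v^\vee v^{\vee*})^{1/2}=(d(\beta)/d(x))^{1/2}v^\vee v^{\vee*}$. Now apply \eqref{eq:rankone}.
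\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Each of (2) and (3) implies (1), as in Theorem \ref{thm:main}. Assume (1). Then $\UC(\Gamma)$ is nuclear, and so is its ucp retract $B_\Phi$. By Theorem \ref{thm:VV}, it remains to prove (2).

Fix a representation $V$. Call a family of self-adjoint elements $T_\alpha\in\cN_{V\otimes\alpha}$ \emph{admissible} if $\sup_\alpha\Tr|T_\alpha|/d(\alpha)<\infty$ and there is a finite set $S'$ with $P_{S'}T_\alpha=T_\alpha$ for all $\alpha$. By Lemma \ref{lem:F} and \eqref{eq:normtrace}, admissible families correspond to finitely supported collections of self-adjoint elements
\[F_x(T)\coloneqq(F_x(T_\alpha))_\alpha\in\sM(\bar x\otimes V,\bar x\otimes V),\qquad x\in I.\]
By \eqref{eq:kappa}, the map $\id\otimes\Phi$ preserves these spaces. So we can define an admissible family $\Phi T$ by $F_x(\Phi T)=(\id\otimes\Phi)(F_x(T))$, or equivalently by $\chi(\Phi T)=(\id\otimes\Phi)(\chi(T))$. This operation is linear and preserves positivity and the set $S'$. The function $m(T)\in\ell^\infty(I)$ given by
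\[m(T)(\alpha)\coloneqq\frac{\Tr(T_\alpha)}{d(\alpha)}=\sum_xd(\bar x\otimes V)\,(\varphi_{\bar x\otimes V}\otimes\id)(F_x(T_\alpha))\]
satisfies $m(\Phi T)=\Phi(m(T))$.

Now let $\theta$ be an $S$-family with $D_U\leq\varepsilon$ and square root $t$. Put $T_\alpha\coloneqq t_\alpha^2$ and $T'\coloneqq\Phi T$. Then $T'$ is positive and $m(T')=1$, so $T'$ is the density of an $S$-family $\theta'$. We claim that $\theta'$ has defect at most $\varepsilon$. By naturality and \eqref{eq:braid},
\[\chi(T_{U\otimes\alpha})=(\id\otimes\sigma_U)(\chi(T))_\alpha,\qquad\chi(1_U\otimes T_\alpha)=(c_U\otimes1)(1_U\otimes\chi(T_\alpha)).\]
Since $\Phi$ commutes with $\sigma_U$, it maps the admissible family $(T_{U\otimes\alpha}-1_U\otimes T_\alpha)_\alpha$ to the corresponding family for $T'$. Let $A^+$ and $A^-$ be the positive and negative parts of the former. By \eqref{eq:D}, we have $m(A^+)+m(A^-)\leq d(U)\varepsilon$. Therefore
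\[\frac{\Tr|T'_{U\otimes\alpha}-1_U\otimes T'_\alpha|}{d(\alpha)}\leq m(\Phi A^+)(\alpha)+m(\Phi A^-)(\alpha)\leq d(U)\varepsilon,\]
which proves the claim.

Let $\xi'$ be the vector \eqref{eq:xi} associated with $\theta'$. By \eqref{eq:sqrt}, its entries are linear combinations of entries of the matrices $\big((\id\otimes\Phi)(F_x(T))\big)^{1/2}$. So they lie in $C_\Phi$. The proof of Theorem \ref{thm:main} now shows that the action on $C_\Phi$ is amenable. Amenability passes to the equivariant quotient $B_\Phi$.
\end{proof}

\section{Exactness and fusion rules}

Finitely supported probability measures on $I$ have an associative convolution
\[(\mu*\nu)(\gamma)\coloneqq\sum_{\alpha,\beta}\mu(\alpha)\nu(\beta)N_{\alpha\beta}^\gamma\frac{d(\gamma)}{d(\alpha)d(\beta)}.\]
Let $[U]$ be the probability measure $\gamma\mapsto\dim\Mor(\gamma,U)\,d(\gamma)/d(U)$. The fusion algebra of $G$ is \emph{weakly amenable} \cite{HI} if there is a net $(w_i)$ of finitely supported probability measures with $\|[U]*w_i-w_i\|_1\to0$ for every $U$. This holds if the fusion rules are commutative: take finite convolution products of the Ces\`aro means $\frac1n\sum_{k<n}[\alpha]^{*k}$. The condition is much weaker than amenability of $\Gamma$, as the free orthogonal quantum groups show.

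\begin{thm}\label{thm:fusion}
If the fusion algebra of $G$ is weakly amenable, then $\Rep G$ has property A. In particular, $C_r(G)$ is exact.
\end{thm}

We first construct families whose defect is small on average. The point is that the set $S$ does not depend on the measure.

\begin{lem}\label{lem:average}
Let $U$ be self-conjugate and $\varepsilon>0$. There are a finite set $S\subseteq I$ and a probability measure $\nu$ on $S$ with the following property. For every finitely supported probability measure $w$, there is an $S$-family such that $w'\coloneqq\nu*w$ satisfies
\[\sum_\alpha w'(\alpha)Q_U(\alpha)\leq2\varepsilon+2d(U)\,\|[U]*w'-w'\|_1^{1/2}.\]
\end{lem}
\begin{proof}
The matrix $\Lambda\coloneqq(N_{U\alpha}^\gamma)_{\gamma,\alpha}$ is symmetric with nonnegative entries. It is bounded on $\ell^2(I)$, since its row sums are at most $d(U)^2$. Choose a finitely supported unit vector $f\geq0$ with $\langle\Lambda f,f\rangle\geq\|\Lambda\|-\varepsilon$. Put $\nu\coloneqq f^2$ and $S\coloneqq\supp f\cup\{\one\}$. Let $k\in\ell^\infty(\Gamma)$ be the central element with $k_x\coloneqq f(x)/d(x)$.

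Given $w$, put $a\coloneqq(w')^{1/2}$ and define positive elements $s_\alpha\in P_S\cN_\alpha$ by
\[(s_\alpha)_\beta\coloneqq d(\alpha)\left(\frac{w(\bar\beta)}{d(\beta)}\right)^{1/2}k_{\alpha\otimes\beta}.\]
Since $N_{\alpha\beta}^x=N_{x\bar\beta}^\alpha$, we have
\[\|s_\alpha\|_2^2=d(\alpha)^2\sum_{\beta,x}N_{x\bar\beta}^\alpha\frac{\nu(x)w(\bar\beta)}{d(x)d(\beta)}=d(\alpha)w'(\alpha).\]
So there is an $S$-family whose square root satisfies $a(\alpha)t_\alpha=s_\alpha$ for all $\alpha$. Where $a(\alpha)=0$, we choose any state supported on $P_S$, which is nonzero because $\one\in S$.

For each $\alpha$ choose a decomposition of $U\otimes\alpha$, and for $v$ in it put
\[p_v\coloneqq\frac{d(\gamma_v)}{d(U)d(\alpha)},\qquad A_v\coloneqq\frac{\Tr\big(vt_{\gamma_v}v^*(1_U\otimes t_\alpha)\big)}{d(\gamma_v)}.\]
Then $\sum_vp_v=1$ and $Q_U(\alpha)=2\sum_vp_v(1-A_v)$. Taking the partial trace over $\beta$ and using $\eta_\alpha^*\eta_\alpha=1$, we get $\|vv^*(1_U\otimes t_\alpha)\|_2^2=\Tr(vv^*)=d(\gamma_v)$. The Cauchy--Schwarz inequality therefore gives $0\leq A_v\leq1$.

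Next we compute
\begin{align*}
\sum_{\alpha,v}a(\alpha)a(\gamma_v)A_v&=\sum_{\alpha,\beta}d(\alpha)\frac{w(\bar\beta)}{d(\beta)}\Tr\big(k_{U\otimes\alpha\otimes\beta}(1_U\otimes k_{\alpha\otimes\beta})\big)\\
&=\sum_{\alpha,\beta,x}d(\alpha)\frac{w(\bar\beta)}{d(\beta)}N_{\alpha\beta}^x\frac{f(x)}{d(x)}(\Lambda f)(x)=\langle\Lambda f,f\rangle,
\end{align*}
where the last step uses $\sum_\alpha d(\alpha)N_{\alpha\beta}^x=d(x)d(\beta)$. Since $a$ is a unit vector, it follows that
\begin{equation}\label{eq:kesten}
\sum_{\alpha,v}a(\alpha)a(\gamma_v)(1-A_v)=\langle\Lambda a,a\rangle-\langle\Lambda f,f\rangle\leq\varepsilon.
\end{equation}

Put $b\coloneqq([U]*w')^{1/2}$. Then $a(\alpha)p_v^{1/2}\leq b(\gamma_v)$. Using \eqref{eq:kesten} and $p_v\leq1$, we obtain
\begin{align*}
\frac12\sum_\alpha w'(\alpha)Q_U(\alpha)&\leq\sum_{\alpha,v}a(\alpha)p_v^{1/2}b(\gamma_v)(1-A_v)\\
&\leq\varepsilon+\sum_{\alpha,v}a(\alpha)p_v^{1/2}|b(\gamma_v)-a(\gamma_v)|.
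\end{align*}
We have $\sum_{\alpha,v}a(\alpha)^2p_v=1$, and each $\gamma$ occurs as $\gamma_v$ for at most $d(U)^2$ pairs $(\alpha,v)$. By the Cauchy--Schwarz inequality, the last sum is at most
\[d(U)\|b-a\|_2\leq d(U)\|[U]*w'-w'\|_1^{1/2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fusion}]
Fix $U$ and $\varepsilon>0$. By Remark \ref{rem:sub} we may assume that $U$ is self-conjugate. Take $S$ and $\nu$ from Lemma \ref{lem:average}, and let $(w_i)$ witness weak amenability. The net $w_i'\coloneqq\nu*w_i$ is asymptotically equal to $(w_i)$, so it is asymptotically invariant too. By Lemmas \ref{lem:average} and \ref{lem:root}\eqref{item:PS}, there are $S$-families $\theta^i$ whose defects $D^i_U$ satisfy
\begin{equation}\label{eq:avg}
\limsup_i\sum_\alpha w_i'(\alpha)D^i_U(\alpha)\leq2\sqrt{2\varepsilon}.
\end{equation}

We now average on the right. For $z\in\cN_W$ and $\gamma\in I$, define $z^\gamma\in\cN_{W\otimes\gamma}$ by $(z^\gamma)_\beta\coloneqq z_{\gamma\otimes\beta}$. The map $z\mapsto z^\gamma$ is a unital $*$-homomorphism. It sends $P_S$ to $P_S$, and it commutes with left partial traces and with intertwiners acting on $W$. Hence
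\[\tilde\theta^i_W(z)\coloneqq\sum_\gamma w_i'(\gamma)\,\theta^i_{W\otimes\gamma}(z^\gamma)\]
defines an $S$-family, and this formula is consistent with \eqref{eq:extend}. Decomposing $\alpha\otimes\gamma$ into irreducible representations, we see that its defect satisfies
\begin{align*}
\tilde D^i_U(\alpha)&\leq\sum_\gamma w_i'(\gamma)\,\|\theta^i_{U\otimes\alpha\otimes\gamma}-\theta^i_{\alpha\otimes\gamma}\circ(\varphi_U\otimes\id)\|\\
&\leq\sum_x([\alpha]*w_i')(x)\,D^i_U(x).
\end{align*}
Since $D^i_U\leq2$, asymptotic invariance and \eqref{eq:avg} give $\limsup_i\tilde D^i_U(\alpha)\leq2\sqrt{2\varepsilon}$ for every fixed $\alpha$.

The $S$-families form a product of state spaces of finite-dimensional $C^*$-algebras. This product is compact, and the defect at $\alpha$ is a continuous function on it. Any cluster point of $(\tilde\theta^i)$ is therefore an $S$-family with $D_U(\alpha)\leq2\sqrt{2\varepsilon}$ for all $\alpha$. So $\Rep G$ has property A, and Theorem \ref{thm:main} applies.
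\end{proof}

In the other direction, equip $I$ with the coarse structure generated by the sets $\{(\alpha,\gamma)\mid\gamma\subseteq U\otimes\alpha\}$.

\begin{thm}\label{thm:Yu}
If $C_r(G)$ is exact, then $I$ has Yu's property A. That is, for all $U$ and $\varepsilon>0$ there are a representation $V$ and probability measures $m_\alpha$, supported on the irreducible summands of $V\otimes\alpha$, such that $\|m_\alpha-m_\gamma\|_1\leq\varepsilon$ whenever $\gamma\subseteq U\otimes\alpha$.
\end{thm}
\begin{proof}
By Theorem \ref{thm:exactA}, there is an $S$-family with $D_U\leq\varepsilon/d(U)^2$. Let $m_\alpha(\bar\beta)$ be the value of $\theta_\alpha$ on the unit of $\End(\alpha\otimes\beta)$. If this value is nonzero, then $\bar\beta\subseteq\bar x\otimes\alpha$ for some $x\in S$. So we can take $V=\bigoplus_{x\in S}\bar x$.

Let $v\in\Mor(\gamma,U\otimes\alpha)$ be an isometry and $g\in\ell^\infty(I)$. Define $z\in\cN_{U\otimes\alpha}$ by $z_\beta\coloneqq g(\bar\beta)\,vv^*\otimes1_\beta$. With $p\coloneqq d(\gamma)/(d(U)d(\alpha))$, we have
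\[\theta_{U\otimes\alpha}(z)=p\,m_\gamma(g),\qquad\theta_\alpha((\varphi_U\otimes\id)(z))=p\,m_\alpha(g).\]
Since $p\geq d(U)^{-2}$, this gives $\|m_\alpha-m_\gamma\|_1\leq\varepsilon$.
\end{proof}

\section{General tensor categories}

Definition \ref{defn:A} involves only intertwiners and their partial traces, so it makes sense in any rigid $C^*$-tensor category with simple unit. The proof that weak amenability implies property A carries over without change. So does the proof that property A implies Yu's property A for the set of simple objects. The fiber functor enters in Theorem \ref{thm:exactA} and in Section 4, through the algebra $C_r(G)$ and the finite-dimensional spaces $L^2_S$. We have not proved an operator algebraic characterization of property A for categories without a fiber functor.

\begin{thebibliography}{KKSV22}

\bibitem[AD87]{AD87} C.~Anantharaman-Delaroche, \emph{Syst\`emes dynamiques non commutatifs et moyennabilit\'e}, Math. Ann. \textbf{279} (1987), 297--315.

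\bibitem[AD02]{AD02} C.~Anantharaman-Delaroche, \emph{Amenability and exactness for dynamical systems and their $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{354} (2002), 4153--4178.

\bibitem[BO08]{BO} N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem[CE77]{CE} M.-D. Choi and E.~G. Effros, \emph{Injectivity and operator spaces}, J. Funct. Anal. \textbf{24} (1977), 156--209.

\bibitem[Cra17]{Cra} J.~Crann, \emph{Inner amenability and approximation properties of locally compact quantum groups}, arXiv:1709.01770.

\bibitem[DCDR24]{DCDR} K.~De~Commer and J.~De~Ro, \emph{Approximation properties for dynamical $W^*$-correspondences}, Adv. Math. (2024).

\bibitem[DLRZ02]{DLRZ} S.~Doplicher, R.~Longo, J.~E. Roberts, and L.~Zsid\'o, \emph{A remark on quantum group actions and nuclearity}, Rev. Math. Phys. \textbf{14} (2002), 787--796.

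\bibitem[GK02]{GK} E.~Guentner and J.~Kaminker, \emph{Exactness and the Novikov conjecture}, Topology \textbf{41} (2002), 411--418.

\bibitem[HHN22]{HHN} E.~Habbestad, L.~Hataishi, and S.~Neshveyev, \emph{Noncommutative Poisson boundaries and Furstenberg--Hamana boundaries of Drinfeld doubles}, J. Math. Pures Appl. \textbf{159} (2022), 313--347.

\bibitem[HI98]{HI} F.~Hiai and M.~Izumi, \emph{Amenability and strong amenability for fusion algebras with applications to subfactor theory}, Internat. J. Math. \textbf{9} (1998), 669--722.

\bibitem[HR00]{HR} N.~Higson and J.~Roe, \emph{Amenable group actions and the Novikov conjecture}, J. Reine Angew. Math. \textbf{519} (2000), 143--153.

\bibitem[KK17]{KK} M.~Kalantar and M.~Kennedy, \emph{Boundaries of reduced $C^*$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017), 247--267.

\bibitem[KKSV22]{KKSV} M.~Kalantar, P.~Kasprzak, A.~Skalski, and R.~Vergnioux, \emph{Noncommutative Furstenberg boundary}, Anal. PDE \textbf{15} (2022), 795--842.

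\bibitem[Kra22]{Kra} J.~Kranz, \emph{Amenability for actions of \'etale groupoids on $C^*$-algebras and Fell bundles}, arXiv preprint, September 2022.

\bibitem[Moa18]{Moa} M.~S.~M. Moakhar, \emph{Amenable actions of discrete quantum groups on von Neumann algebras}, arXiv preprint, 2018.

\bibitem[Mon20]{Mon} N.~Monod, \emph{Gelfand pairs admit an Iwasawa decomposition}, Math. Ann. \textbf{378} (2020), 605--611.

\bibitem[NT13]{NT} S.~Neshveyev and L.~Tuset, \emph{Compact quantum groups and their representation categories}, Cours Sp\'ecialis\'es 20, Soc. Math. France, 2013.

\bibitem[NY14]{NY14} S.~Neshveyev and M.~Yamashita, \emph{Categorical duality for Yetter--Drinfeld algebras}, Doc. Math. \textbf{19} (2014), 1105--1139.

\bibitem[NY16]{NY16} S.~Neshveyev and M.~Yamashita, \emph{Drinfeld center and representation theory for monoidal categories}, Comm. Math. Phys. \textbf{345} (2016), 385--434.

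\bibitem[Oza00]{Oza} N.~Ozawa, \emph{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000), 691--695.

\bibitem[QAP26]{QAP} \emph{Quasicentral approximation properties for actions of unitary tensor categories}, arXiv:2612.07496.

\bibitem[VV07]{VV} S.~Vaes and R.~Vergnioux, \emph{The boundary of universal discrete quantum groups, exactness, and factoriality}, Duke Math. J. \textbf{140} (2007), 35--84.

\bibitem[VVV10]{VVV} S.~Vaes and N.~Vander~Vennet, \emph{Poisson boundary of the discrete quantum group $\widehat{A_u(F)}$}, Compos. Math. \textbf{146} (2010), 1073--1095.

\bibitem[Yu00]{Yu} G.~Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. \textbf{139} (2000), 201--240.

\end{thebibliography}

\end{document}
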